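\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\f}{\mathfrak}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Automorphic forms that vanish only on complex hyperbolic
mirrors.} December 2026.

\bigskip

The note [B2] constructs an automorphic form on complex hyperbolic space
$CH^4$ whose divisor is the mirror arrangement that occurs in the description
[A-C-T] of the moduli space of cubic surfaces. Here we determine the dimensions
in which an arithmetic group can have a form of this kind.

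Let $n\ge2$, and identify $CH^n$ with the unit ball. An automorphic form of real
weight $k$ for a lattice $\Gamma\subset PU(n,1)$ is a nonzero holomorphic
function $\Psi$ such that $\|\Psi\|=|\Psi|(1-|z|^2)^{k/2}$ is invariant under
$\Gamma$. We call $\Psi$ \emph{reflective} if it has zeros and they all lie on
mirrors of complex reflections in $\Gamma$. The multiplicities are arbitrary,
and $\Gamma$ need not be a congruence group or be generated by reflections. We
write $\cE$ for the Eisenstein integers and $\cE^{n,1}$ for the lattice with
form $|x_1|^2+\dots+|x_n|^2-|x_0|^2$, so our signs are opposite to those of [B2].

\begin{theorem}
{\rm(a)} Some arithmetic lattice in $PU(n,1)$ has a reflective form if and only
if $n\le13$.

{\rm(b)} Some cocompact arithmetic lattice in $PU(n,1)$ has a reflective form if
and only if $n\le6$.

{\rm(c)} If an arithmetic lattice in $PU(13,1)$ has a reflective form, then it
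is commensurable with $PU(L)$ and its reflections preserve $L$, where $L$ is
$\cE^{13,1}$ or the even unimodular lattice $II_{26,2}$ with an Eisenstein or a
Gaussian structure. All three cases occur.
\end{theorem}

The mirrors of $\cE^{n,1}$ are orthogonal to the vectors of norms 1 and 2. Let
$\cH_1$ and $\cH_2$ be the sums of the mirrors of these two kinds.

\begin{theorem}
Let $a,b\ge0$ be integers, not both zero. Then $a\cH_1+b\cH_2$ is the divisor of
an automorphic form for $PU(\cE^{n,1})$ if and only if either $n\le7$, or
$8\le n\le13$ and $a=6(15-n)b$. In particular a form with divisor $\cH_1$ exists
exactly when $n\le7$. It has weight $8-n$.
\end{theorem}

The result of [B2] is the case $n=4$, $(a,b)=(1,0)$. Allcock and Freitag [A-F]
added the case $n=4$, $(a,b)=(0,1)$. Other examples are in [A2], [Ba], [F-S] and
[W-W]; the one for the Eisenstein structure on $II_{26,2}$ is in [A2]. Maeda and
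Ohara [M-O] excluded reflective forms in large dimension over imaginary
quadratic fields of odd discriminant, assuming a bound on the ratio of the
multiplicities to the weight. For the groups $O(l,2)$ over $\Q$ with $l\ge3$,
Wang [Wa] showed that reflective forms exist only for $l\le20$ and $l=22,26$.
That does not settle our problem, since a reflective form on the ball need not
come from a reflective form on $O(2n,2)$, as the case $n=12$ of Theorem 2 shows.
We prove nothing about nonarithmetic lattices.

We construct the forms first. For the bounds we turn a reflective form into a
linear relation between small Fourier coefficients of cusp forms of weight
$n+1$, and then find cusp forms that violate it. The first of these steps uses
the method of cycle integrals and M\"obius inversion of Metzler [Me] and Yao
[Y]. Yao's converse theorem for Borcherds products assumes that the field is
imaginary quadratic and that the lattice splits a suitable hyperbolic plane. We
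avoid such assumptions by changing the lattice and allowing Atkin--Lehner
involutions in the modular group.

\paragraph{The forms for $\cE^{n,1}$.}
We use Theorem 13.3 of [B1] in the following form. Let $M$ be an even lattice of
signature $(2l,2)$, put $Q(v)=(v,v)/2$, and let $SL_2(\Z)$ act on
$\mathbb C[M'/M]$ by
$$\rho(T)e_\gamma=e^{-2\pi iQ(\gamma)}e_\gamma,\qquad
\rho(S)e_\gamma=i^{\,l-1}|M'/M|^{-1/2}\sum_\delta e^{2\pi i(\gamma,\delta)}e_\delta .$$
Let $\sum c_\gamma(m)q^me_\gamma$ be a weakly holomorphic modular form of weight
$1-l$ and type $\rho$ with integer coefficients. Then the group of automorphisms
of $M$ fixing it has a meromorphic automorphic form, with unitary character, of
weight $c_0(0)/2$ and divisor
$\frac12\sum_{v\in M',\,Q(v)>0}c_v(-Q(v))\,v^\perp$.

Take $M=\cE^{n,1}$ with $Q$ the hermitian norm, so that $M'=M/\sqrt{-3}$. Put
$$\theta=\sum_{x\in\cE}q^{|x|^2}=1+6q+O(q^3),\qquad
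\Delta_3=\eta(\tau)^6\eta(3\tau)^6=q-6q^2+\cdots .$$
Let $f=\sum c(j)q^j\in\Z[\theta,\Delta_3^{-1}]$ have weight $1-n$. Under
$\Gamma_0(3)$ both $f$ and $e_0$ transform by the character
$(\frac\cdot3)^{n+1}$, and the functional equations of $\theta$ and $\eta$ give
$f|S=(i\sqrt3)^{n-1}f(\tau/3)$. We apply the usual lift (see [S]), summing
$(f|g)\rho(g)^{-1}e_0$ over $g=1,S,ST,ST^2$. The result is the form
$$fe_0+\sum_{\gamma\in M'/M}\ \sum_{j/3\equiv-Q(\gamma)\bmod1}c(j)q^{j/3}e_\gamma$$
of type $\rho$. Its automorphic form has weight $c(0)$. On $CH^n$ the vectors $v$
and $v/\sqrt{-3}$ have the same hyperplane, so the restriction to $CH^n$ has
divisor $\sum_{v\in M,\,Q(v)>0}c(-Q(v))v^\perp$. If $f=bq^{-2}+aq^{-1}+O(1)$,
this is $6(a\cH_1+b\cH_2)$. A sixth root is then a form of weight $c(0)/6$ with
divisor $a\cH_1+b\cH_2$. The existence part of Theorem 2, and so of Theorem 1(a),
follows from
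\begin{align*}
\theta^{7-n}/\Delta_3&=q^{-1}+6(8-n)+\cdots&&(n\le7),\\
\theta^{j}/\Delta_3^2&=q^{-2}+6(15-n)q^{-1}+18(j^2+3j+5)+\cdots&&(j=13-n\ge0).
\end{align*}

\paragraph{The cocompact examples.}
Write $n=2a+b\le6$ with $b\in\{0,1\}$, and put
$M=II_{2,2}\oplus E_8^a\oplus D_4^b$. If $\theta_{D_4}$ is the vector valued
theta function of $D_4$, then $E_4^{3-a-b}\theta_{D_4}^b/\eta^{24}$ has weight
$-2n$ and type $\rho$. It gives a holomorphic form of positive weight. The zeros
are orthogonal to the vectors $v\in M$ with $Q(v)=1$ and the vectors $v\in M'$
with $Q(v)=1/2$. The real reflections in these vectors preserve $M$.

The lattice $M$ has an isometry $\zeta$ with $\zeta^4-\zeta^2+1=0$. On
$II_{2,2}$, viewed as the ring of $2\times2$ integer matrices, and on $D_4$,
viewed as the Hurwitz order, we multiply on the left by a unit of order 3 and on
the right by a unit of order 4. On
$E_8=\{(x,y)\in D_4'\oplus D_4':x-y\in D_4\}$ we use the diagonal action. So
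$(\,,)$ is the trace of a hermitian form over $K=\Q(\zeta_{12})$, whose
signatures must be $(n,1)$ and $(n+1,0)$. The centralizer of $\zeta$ acts on
$CH^n$ as a cocompact arithmetic lattice.

No hyperplane $v^\perp$ contains $CH^n$, so our form has nonzero restriction.
The restriction has zeros, since otherwise $\log\|\Psi\|$ would be strictly
superharmonic and attain a minimum. If one of the above $v^\perp$ meets $CH^n$,
then $Kv$ is positive definite. The vectors $\zeta^jv$ generate a simply laced
root system of rank 4 whose components are permuted transitively by $\zeta$. It
is not $A_4$, which has no automorphism of order 12, so it is $A_1^4$, $D_4$ or
$A_2^2$. Its Weyl group has an element acting on $Kv$ as $-1$ in the first two
cases and as $\zeta^4$ in the last. This element is a complex reflection with
mirror $v^\perp$. This proves the existence part of Theorem 1(b).

For $n=6$ we have $M=II_{26,2}$. Using $\zeta^4$ or $\zeta^3$ in place of $\zeta$
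we get root systems $A_2$ or $A_1^2$ and reflective forms on $CH^{13}$. So all
three cases of Theorem 1(c) occur.

\paragraph{Choice of a lattice.}
From now on $n\ge4$, $\kappa=n+1$, and $\Psi$ is a reflective form of weight $k$
for an arithmetic lattice $\Gamma$.

By the classification of arithmetic groups, $\Gamma$ lies in the group of
projective unitary similitudes of a central simple algebra with involution, of
degree $\kappa$ over a CM field $K$. A reflection is represented by a semisimple
element $s$ with an eigenvalue $\lambda$ of multiplicity $n$. Then $\lambda\in K$
and $s-\lambda$ has rank one, so the algebra is that of a hermitian space $V$
over $K$. Let $F$ be the maximal real subfield of $K$ and $d$ its degree. We
scale $Q(v)=\langle v,v\rangle$ to have signature $(n,1)$ at the first real place
and to be positive definite at the others. The group $\Gamma$ is cocompact
exactly when $d>1$. Its reflections are
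$$x\mapsto x-(1-\xi)\langle x,v\rangle v/Q(v),$$
with $Q(v)$ totally positive and $\xi\ne1$ a root of unity in $K$. They lie in
the arithmetic group $\tilde\Gamma$ of elements of $U(V)$ whose image is in
$\Gamma$ and whose determinant is a root of unity.

\begin{lemma}
The group $\tilde\Gamma$ preserves an $O_K$-lattice $L$ with the following
properties, where $\f s=\langle L,L\rangle$ and $\f c=\Tr_{K/F}\f s$. We have
$Q(L)\subset\f c$, and for every prime $\f p$ of $F$ there is an isotropic
$v_0\in L_{\f p}$ with $\langle v_0,L_{\f p}\rangle=\f s_{\f p}$.
\end{lemma}

\begin{proof}
Any invariant lattice is self-dual at almost all unramified primes, and has the
required properties there. We modify it at each remaining prime, and drop the
subscript $\f p$. At a split prime the lattice is the sum of two lattices in dual
spaces, and we replace the second by the dual of the first.

Otherwise let $\f P$ be the prime above $\f p$. Take $L$ maximal among the
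invariant lattices on which $Q$ is integral, and let $L'$ be its dual for the
trace form $\Tr_{K/F}\langle\,,\rangle$. The trace form is integral on
$M=L+(\f PL'\cap\f P^{-1}L)$, so $Q$ is additive modulo $O_F$ on $M$. Its kernel
is an invariant $O_K$-lattice, hence is $L$. If $\f p$ is inert then $Q$ is
integral on $M$, so $M=L$. If $\f p$ is ramified then $Q(M)\subset\f p^{-1}$, so
$M/L$ has length at most one. Now $M/L$ is the $\f P$-torsion of $\f P(L'/L)$.
Hence a Jordan splitting has the form $L=L_0\oplus L_1\oplus L_2$, with
$L_0'=L_0$, $L_1'=\f P^{-1}L_1$, and $L_2$ of smaller scale and rank at most one.
In the inert case $L_2=0$.

In the inert case $L_0$ or $L_1$ has rank at least 3 and is therefore isotropic.
We take $L$ or $L'$ accordingly. In the ramified case let $\f D$ be the different
of $K/F$. If $L_0\ne0$ then its rank is at least 2, because $\f D\ne(1)$, and it
is isotropic by Chevalley's theorem and Hensel's lemma. Here $\f s=\f D^{-1}$. If
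$L_0=0$ then $L_1$ is isotropic and $\f s=\f P\f D^{-1}$. In both cases
$\f c=O_F$, and we take for $v_0$ a primitive isotropic vector of $L_0$ or $L_1$
respectively.
\end{proof}

Fix any such $L$. Then $\f s\f D=\f c\f n$, where $\f D$ is the different of
$K/F$ and $\f n$ is a product of distinct ramified primes. Put
$\f N=\f n\bar{\f n}$, let $\f f$ be $\f c$ times the different of $F$, and put
$L^\sharp=\{v:\langle v,L\rangle\subset\f s\}$. On $L^\sharp/L$ the form $Q$ is
well defined modulo $\f c$. We write $\Nm$ for absolute norms and $d_K$ for the
absolute value of the discriminant of $K$.

\paragraph{Modular forms.}
Let $\A$ be the adeles of $F$, and let $G$ be the group over $F$ of pairs
$(g,t)\in GL_2\times K^\times$ with $\det g=t\bar t$. Put
$$T(b)=\left(\begin{pmatrix}1&b\\0&1\end{pmatrix},1\right),\quad
D(t)=\left(\begin{pmatrix}t\bar t&0\\0&1\end{pmatrix},t\right),\quad
w=\left(\begin{pmatrix}0&-1\\1&0\end{pmatrix},1\right).$$
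Let $Z$ be the group of scalars $(a,a)$, and let $B$ be generated by $Z$, the
$T(b)$ and the $D(t)$. The Weil representation of $SL_2(\A)$ on Schwartz
functions on $V_\A$, for the standard character $\psi$, extends to $G(\A)$, with
$$T(b)\phi(v)=\psi(bQ(v))\phi(v),\qquad D(t)\phi(v)=|t|^{\kappa/2}\phi(tv).$$
Here $|t|$ is the idele norm of $K$. The group $Z$ acts by a character of order
at most 2, and $w$ acts at each place as a root of unity times the Fourier
transform. The sum $\sum_{v\in V}\phi(v)$ is invariant under $G(F)$.

Let $\cS$ be spanned by the characteristic functions $\phi_\mu$ of the finite
adelic cosets $\mu+\hat L$, for $\mu\in L^\sharp/L$. Let $\cK_{\f p}$ be generated
by $Z(F_{\f p})$, $D(O_{K,\f p}^\times)$, $T(\f f_{\f p}^{-1})$ and
$w_{\f p}=D(\varepsilon)^{-1}w$, where $\varepsilon$ generates
$(\f f\f n)_{\f p}$. The $\psi$-duals of $L_{\f p}$ and $L^\sharp_{\f p}$ are
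$\varepsilon^{-1}L^\sharp_{\f p}$ and $\varepsilon^{-1}L_{\f p}$, so the
restricted product $\cK$ of these groups preserves $\cS$. Up to scalars,
$\cK_{\f p}$ consists of the pairs with $t$ a unit and $g$ in the completion of
$\left(\begin{smallmatrix}O_F&\f f^{-1}\\ \f f\f N&O_F\end{smallmatrix}\right)$,
together with their products with the Atkin--Lehner element $w_{\f p}$ if
$\f p\mid\f N$. So $G(F_{\f p})=B(F_{\f p})\cK_{\f p}$.

Define the height $H$ on $G(\A)$ to be left invariant under $Z$ and the $T(b)$,
right invariant under $\cK$ and $SO_2^d$, and equal to $|t|$ on $D(t)$. Put
$H_0=\Nm(\f f\f n)^{-1/2}=(d_K\Nm\f s)^{-1/2}$, the norms being those of ideals
of $K$. Then
\begin{equation}\label{sep}
H(h)H(\gamma h)\le H_0^2\qquad\text{for }\gamma\in G(F)\setminus B(F).
\end{equation}
Indeed, by the Bruhat decomposition and the product formula we may take
$\gamma=w$. At a real place $H(h)H(wh)\le1$. At a finite place $\log H$ measures
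height towards the end $\infty$ of the tree of $PGL_2$, starting from the point
fixed by $\cK_{\f p}$. The element $w_{\f p}$ fixes this point and exchanges the
ends $0$ and $\infty$. So $H(h)H(w_{\f p}h)\le1$, which says that
$H(h)H(wh)\le|\varepsilon|$.

A \emph{function of weight $\kappa$} is a map $g:G(\A)\to\cS^*$ with
$g(hs)(\phi)=g(h)(s\phi)$ for $s\in\cK$, which at each real place has weight
$\kappa$ under $SO_2$ and is invariant under positive scalars and $D(U(1))$. It
is determined by the functions
$$g_t(\tau)=(H^{-\kappa/2}g)\bigl(D(t)\,T(\operatorname{Re}\tau)D(\sqrt y)\bigr).$$
Here $t$ is a finite idele of $K$, $\tau$ is in the product of $d$ upper half
planes, and $y=\operatorname{Im}\tau$. It is a modular form if it is left
invariant under $G(F)$ and the $g_t$ are holomorphic, including at the cusps. We
use the Petersson product on $Z(\A)G(F)\backslash G(\A)$. The cusp forms make up
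a finite dimensional space, and have expansions
$$g_t(\tau)(\phi_\mu)=\sum_{m\gg0}c_g(t,m,\mu)q^m,\qquad q^m=e^{2\pi i\Tr(m\tau)}.$$

By the transformation laws, $c_g$ is a function on the set of \emph{indices}.
These are the triples $x=(t,m,\mu)$ with $m\in F$ totally positive and
$t\bar tm\equiv Q(\mu)\bmod\hat{\f c}$, where we identify $(t,m,\mu)$ with
$(\alpha ut,m/\alpha\bar\alpha,u\mu)$ for $\alpha\in K^\times$ and
$u\in\hat O_K^\times$. To an index we attach the ideal of $F$ and the \emph{size}
$$\f m(x)=t\bar tm\,\f c^{-1},\qquad \nu(x)=H_0\Nm(\f m(x)\f c),$$
and the number $e(x)$ of roots of unity in $K$ that fix $\mu$. There are only
finitely many indices of bounded size. Cusp forms are bounded on $G(\A)$, so
$c_g(x)=O(\nu(x)^{\kappa/2})$. A nonzero integral ideal $\f a$ of $K$, generated
by an idele $a$, acts on indices by $\f ax=(at,m,a\mu)$, and
$\nu(\f ax)=\nu(x)\Nm\f a$.

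A \emph{line} will mean a subspace $\ell=Kv$ with $Q(v)$ totally positive. Its
\emph{type} is the index $x(\ell)=(t,Q(v),tv)$, where $t$ is chosen so that
$\langle tv,\hat L\rangle=\hat{\f s}$. This says that $tv$ is primitive in
$\hat L^\sharp$.

\begin{lemma}
Let $x=(t,m,\mu)$ be an index.

{\rm(i)} There is a line of type $x$.

{\rm(ii)} The number of vectors $v$ in a line $\ell$ with $Q(v)=m$ and
$tv\in\mu+\hat L$ is $e(x)$ times the number of ideals $\f a$ with
$\f ax(\ell)=x$.

{\rm(iii)} If $x=x(\ell)$ and $\ell^\perp$ is the mirror of a reflection in
$\Gamma$ with eigenvalue $\xi$, then there is an integral ideal $\f b$ of $K$
with
\begin{equation}\label{root}
\f b\mu=0,\qquad \f m(x)\f b=(1-\xi)\f n\f D^{-1},\qquad
\nu(x)^2=\frac{\Nm(1-\xi)}{d_K\Nm\f b}\le\frac{4^d}{d_K}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Take $v_0$ as in Lemma 1. We can choose $u\in\mu+L_{\f p}$ so that
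$\langle u,v_0\rangle$ generates $\f s_{\f p}$. As $\lambda$ runs through
$O_{K,\f p}$, the vector $u+\lambda v_0$ stays primitive and its norm runs through
$Q(u)+\f c_{\f p}$. So the conditions on $v$ can be met at every prime. At almost
all primes they just say that $v\in L_{\f p}$ and $Q(v)=m$. Now apply strong
approximation to the indefinite quadric $Q(v)=m$.

(ii) For each such $v$ the vector $tv$ generates the completion of
$\f a(\ell\cap L^\sharp)$ for some $\f a$. The ideals obtained are exactly those
with $\f ax(\ell)=x$. Two vectors give the same ideal if and only if they differ
by a unit of relative norm 1, that is a root of unity, which fixes $\mu$.

(iii) Put $u=tv$ and $\f b=(1-\xi)\f s/Q(u)$. The reflection preserves $L$, so
$\f bu\subset\hat L$. As $u$ is primitive in $\hat L^\sharp\supset\hat L$, the
ideal $\f b$ is integral. The formulas follow from the definitions.
\end{proof}

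For a function $\Phi$ of weight $\kappa$ on $B(F)\backslash G(\A)$ put
$P\Phi(h)=\sum_{\gamma\in B(F)\backslash G(F)}\Phi(\gamma h)$. For an index $x$
and a bounded real function $\chi$ of $d$ positive variables $Y_j$, define
$\Phi=\Phi_{x,\chi}$ by
$$\Phi_t(\tau)(\phi_\mu)=e(x)\sum_{m:\,(t,m,\mu)=x}\chi(Y)q^m,\qquad Y_j=4\pi m_jy_j.$$
In each term we have
\begin{equation}\label{height}
\textstyle\prod_j Y_j=(4\pi)^d\,\nu(x)\,H/H_0 .
\end{equation}
Haar measure in the coordinates $T(b)D(t)s$ is $H^{-1}db\,d^\times t\,ds$. So
unfolding shows that $\Phi_{x,\chi}$ has $L^1$ norm $O(\nu(x)^{-(n-1)/2})$, and
that for cusp forms $g$
\begin{equation}\label{unfold}
(g,P\Phi_{x,\chi})=C\,\nu(x)^{-n}c_g(x)\int\chi\,d\sigma,\qquad
d\sigma=\prod_jY_j^{n-1}e^{-Y_j}dY_j,
\end{equation}
where $C>0$ is a constant.

\paragraph{A relation between Fourier coefficients.}
By the type of a zero $\ell^\perp$ of $\Psi$ we mean $x(\ell)$. Let $\nu_0$ be the
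largest size of such a type.

\begin{lemma}
There is a real function $\beta$ on the indices of size at most $\nu_0$ such that
$\sum_x\beta(x)c_g(x)=0$ for every cusp form $g$. On indices of size $\nu_0$, it
is positive at the types of zeros of $\Psi$ and vanishes elsewhere.
\end{lemma}

\begin{proof}
Let $\Gamma_0\subset\tilde\Gamma\cap SU(V)$ be a neat subgroup of finite index
acting trivially on $L^\sharp/L$. The stabilizer $\Gamma_\ell$ of a line in
$\Gamma_0$ fixes it pointwise. Put $X=\Gamma_0\backslash CH^n$ and
$X_\ell=\Gamma_\ell\backslash\ell^\perp$. With
$dd^c=\frac i{2\pi}\partial\bar\partial$ and $\Omega=-dd^c\log(1-|z|^2)$, put
$\vol(X)=\int_X\Omega^n$ and $\vol(\ell)=\int_{X_\ell}\Omega^{n-1}$. The lines of
type $x$ fall into finitely many $\Gamma_0$-orbits. The sum $\vol(x)$ of their
volumes is positive by Lemma 2(i).

At the first real place put $R=|\langle v,z\rangle|^2/|\langle z,z\rangle|$, where
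the negative vector $z$ represents a point of $CH^n$, and
$$\varphi(v)=e^{-4\pi R}\bigl(\Omega-2i\,\partial R\wedge\bar\partial R/R\bigr).$$
Kudla and Millson [K-M] show that this is a closed $(1,1)$-form and that
$e^{-2\pi Q(v)}\varphi(v)$ is a Schwartz function of weight $\kappa$. Using
Gaussians at the other real places we get a $G(F)$-invariant function $\Theta$ of
weight $\kappa$, with values in closed forms on $X$, such that
$$\Theta_t(\tau)(\phi)=\sum_{v\in V}\phi(tv)\varphi(\sqrt{y_1}\,v)q^{Q(v)}.$$
Define
$$g_\ell=\frac1{\vol(\ell)}\int_{X_\ell}\Theta\wedge\Omega^{n-2}
-\frac1{\vol(X)}\int_X\Theta\wedge\Omega^{n-1}.$$
We will prove three facts about these functions.

The first is that, if $a_\ell$ is the order of $\Psi$ along $\ell^\perp$, then
\begin{equation}\label{stokes}
\sum_{\ell\bmod\Gamma_0}a_\ell\vol(\ell)\,g_\ell=0 .
\end{equation}
This comes from pairing the equation of currents
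$dd^c\log\|\Psi\|^2=\operatorname{div}\Psi-k\Omega$ with the closed forms
$\Theta\wedge\Omega^{n-2}$ and $\Omega^{n-1}$. If $X$ has cusps we must check
convergence and boundary terms. Use Siegel coordinates $(z_1,z')$ at a cusp, and
put $r=\operatorname{Im}z_1-|z'|^2$. The part $r>r_0$ has volume $O(r_0^{-n})$ in
$X$ and $O(r_0^{1-n})$ in $X_\ell$. Going into the cusp contracts just one complex
line of $V$, by the factor $r^{-1/2}$. So the sum of the norms of the terms of
$\Theta_t(\tau)(\phi)$ is $O(r)$, and all the integrals converge absolutely. In
these coordinates $\log|\Psi|$ is bounded above for large $r$ by Koecher's
principle, and its mean over a horosphere is a convex function of $r$. Hence the
mean of $|\log\|\Psi\||$ is $O(r)$. Cutting off with a fixed smooth function of
$\log(r/r_0)$ therefore causes an error $O(r_0^{2-n})$, which tends to 0.

The second fact is that $g_\ell$ is a cusp form depending only on $x(\ell)$, and
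that these forms span all cusp forms. We use the Siegel--Weil formula [We,
Th\'eor\`eme 5]. For a hermitian space $W$ of dimension greater than 2 and a
Schwartz function $\phi$ on $W_\A$, it says that the mean of
$\sum_{v\in W}\phi(s^{-1}v)$ over $s\in U(W)(F)\backslash U(W)(\A)$ is
$\sum_{\gamma\in B(F)\backslash G(F)}(\gamma\phi)(0)$. The mean over $SU(W)$ is
the same. To see this, note that each nonzero $v$ is fixed by a subgroup $U(1)$
complementary to $SU(W)$. Translation by this subgroup multiplies the
contribution of the orbit of $v$ to the $SU(W)$-mean by a positive character of
the compact group $U(1)(F)\backslash U(1)(\A)$, and so leaves it unchanged. For
indefinite $W$, strong approximation identifies the $SU(W)$-mean with the mean
over any sufficiently small arithmetic subgroup's quotient of the real group.

Let $W$ be the orthogonal complement of $\ell$ in $V$. The restriction of
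$\varphi(v)$ to $X_\ell$ depends only on the component of $v$ in $W$, and
$\varphi(0)=\Omega$. So on $X_\ell$ the function $\Theta$ is a finite sum of
products of theta functions of $\ell$ and of $W$. Apply the Siegel--Weil formula
to $W$ and use the $G(F)$-invariance of the theta functions of $\ell$. We find
that the first term of $g_\ell$ is $P\Phi$, where
$\Phi_t(\tau)(\phi)=\sum_{v\in\ell}\phi(tv)q^{Q(v)}$. By the same formula for $V$,
the second term removes the contribution of $v=0$. By Lemma 2(ii),
$$g_\ell=g_x:=\sum_{\f a}P\Phi_{\f ax,1},\qquad x=x(\ell).$$
The sum converges in $L^1$ because $(n-1)/2>1$. So $g_x$ is holomorphic and
integrable, hence a cusp form. If a cusp form $g$ is orthogonal to every $g_x$,
then \eqref{unfold} gives $\sum_{\f a}\nu(\f ax)^{-n}c_g(\f ax)=0$ for all $x$.
The terms are $O(\nu(\f ax)^{-(n-1)/2})$, so M\"obius inversion over ideals
converges absolutely and gives $c_g=0$. This proves the second fact.

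Define the primitive coefficients $p_g$ of a cusp form recursively by
$$c_g(x)=e(x)\sum_{(\f a,x'):\ \f ax'=x}p_g(x').$$
The third fact is that
\begin{equation}\label{sym}
\vol(x)\,p_{g_x}(x')=\vol(x')\,p_{g_{x'}}(x).
\end{equation}
Let $u_\ell$ be a unit vector spanning $\ell$ at the first place, and put
$\vartheta_x=\sum_{x(\ell)=x}\varphi(u_\ell)$. If $x=(t,m,\mu)$ and $y_1=1/m_1$,
Lemma 2(ii) shows that the coefficient of $q^m$ in $\Theta_t(\tau)(\phi_\mu)$ is
$e(x)\sum_{\f ax'=x}\vartheta_{x'}$. So the left side of \eqref{sym} is
$$\sum_{\substack{\ell\bmod\Gamma_0\\x(\ell)=x}}\int_{X_\ell}\vartheta_{x'}\wedge\Omega^{n-2}
-\frac{\vol(x)}{\vol(X)}\int_X\vartheta_{x'}\wedge\Omega^{n-1}.$$
Unfold the last integral, and integrate along the fibers of the orthogonal
projections to the hyperplanes of type $x'$. This gives a constant times
$\vol(x')$, so the second term is symmetric. The first term unfolds to the sum,
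over the $\Gamma_0$-orbits of pairs $(\ell,\ell')$ of types $(x,x')$, of
$$\int_{(\Gamma_\ell\cap\Gamma_{\ell'})\backslash\ell^\perp}\varphi(u_{\ell'})\wedge\Omega^{n-2}.$$
For $\ell\ne\ell'$ choose the unit vectors so that
$\langle u_\ell,u_{\ell'}\rangle$ is real and at most 0. The reflection of order 2
in $u_\ell-u_{\ell'}$ exchanges them and commutes with
$\Gamma_\ell\cap\Gamma_{\ell'}$. So this integral is symmetric in $\ell$ and
$\ell'$, which proves \eqref{sym}.

Now write \eqref{stokes} as $\sum_x\alpha(x)\vol(x)g_x=0$, where $\alpha$ is
positive at the types of zeros and vanishes elsewhere. Taking the primitive
coefficient at $x'$ and using \eqref{sym}, we get $\sum_x\alpha(x)p_g(x)=0$ for
$g=g_{x'}$, and hence for every cusp form $g$. Finally, $p_g(x)-c_g(x)/e(x)$ is a
fixed linear combination of coefficients at indices of smaller size.
\end{proof}

\paragraph{A bound for all fields.}
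The next argument is a version of H\"ormander's $L^2$ method. The idea of
concentrating a Poincar\'e series on an embedded set also underlies Mui\'c's
nonvanishing criterion [Mu].

\begin{lemma}
We have $n-1\le4\pi\nu_0^{1/d}\le8\pi d_K^{-1/2d}$.
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{root}. Put $r=4\pi\nu_0^{1/d}$ and
suppose that $r<n-1$. Let $\chi=\max\bigl(0,\sum_j(1/r-1/Y_j)\bigr)$. Where
$\chi>0$ we have $Y_j^2\partial_j\chi=1$, so integration by parts gives
\begin{equation}\label{ray}
\int\sum_j(Y_j\partial_j\chi)^2d\sigma=\int\sum_j\partial_j\chi\,d\sigma
=\int\chi\sum_j\Bigl(1-\frac{n-1}{Y_j}\Bigr)d\sigma<(n-1)\int\chi^2d\sigma .
\end{equation}
Where $\chi>0$ the harmonic mean of the $Y_j$ exceeds $r$, and so
$\prod Y_j>r^d$. Replace $\chi$ by a smooth approximation with compact support in
this region, keeping the strict inequality between the two ends of \eqref{ray}.

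Put $u=\sum_x\beta(x)\nu(x)^nP\Phi_{x,\chi}$. By \eqref{unfold} and Lemma 3, $u$
is orthogonal to all cusp forms. By \eqref{height} each $\Phi_{x,\chi}$ that
occurs is supported in $H>H_0$. By \eqref{sep} the translates of this set under
different cosets of $B(F)$ are disjoint. Let
$\Lambda_j=-2iy_j^2\partial/\partial\bar\tau_j$ be the lowering operators.
Parseval's formula now gives
$$\|u\|^2=A\int\chi^2d\sigma,\qquad
\sum_j\|\Lambda_ju\|^2=A\int\sum_j(Y_j\partial_j\chi)^2d\sigma,$$
with $A=C\sum_xe(x)\beta(x)^2\nu(x)^n>0$.

On the other hand, the commutation relation between raising and lowering
operators gives $\Lambda_j\Lambda_j^*\ge\kappa-2=n-1$. So the spectrum of
$\Lambda_j^*\Lambda_j$ lies in $\{0\}\cup[n-1,\infty)$. These operators commute,
being shifted Casimir operators of different factors. Their common kernel
consists of the square integrable holomorphic forms, which are the cusp forms.
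Therefore $\sum_j\|\Lambda_ju\|^2\ge(n-1)\|u\|^2$, contradicting \eqref{ray}.
\end{proof}

\paragraph{The bound 6.}
Suppose that $d>1$ and $n\ge7$. Lemma 4 gives $d_K^{1/2d}\le4\pi/3<4.19$. A totally
complex field of degree at least 6 has root discriminant greater than $4.5$ (see
[O]), so $d=2$ and $d_K<308$. The totally complex quartic fields in this range
have discriminants 117, 125, 144, 189, 225, 229, 256, 257 and 272, one field for
each [G]. The CM fields among them are $\Q(\zeta_5)$, $\Q(\zeta_{12})$,
$\Q(\sqrt5,\sqrt{-3})$ and $\Q(\zeta_8)$, with $d_K=125$, 144, 225 and 256. They
have class number one, so every index has a representative with $t=1$, and there
is only one cusp.

Lemma 4 also gives $\nu_0^2\ge(3/2\pi)^4>1/20$. So a zero whose type has size
$\nu_0$ satisfies $\Nm(1-\xi)/\Nm\f b>d_K/20$ in \eqref{root}. Now $\Nm(1-\xi)$ is
16 for $\xi=-1$, is 9 for $\xi$ of order 3, and is at most 5 otherwise. Only
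$\Q(\zeta_8)$ has an ideal of norm 2. It follows that $\f b=(1)$, and that either
$\xi=-1$, or $\xi$ has order 3 and $K=\Q(\zeta_{12})$. Hence all these types have
$\mu=0$ and the same ideal $\f m_0=(1-\xi)\f n\f D^{-1}$. This must be an ideal of
$F$, which determines $\f n$. There remain the five cases in the first four
columns of the table below.

We will find a scalar Hilbert cusp form of weight 6 whose expansion begins at
$\f m_0$. We use the Eisenstein series of level one
$$E_j=1+\frac4{\zeta_F(1-j)}\sum_{0\ll m\in\f c}\sigma_{j-1}(m\f c^{-1})q^m,
\qquad\sigma_{j-1}(\f m)=\sum_{\f a\mid\f m}\Nm\f a^{\,j-1}.$$
The values of $4/\zeta_F(1-j)$ for $j=2,4,6$ are
$$120,\ 240,\ \tfrac{2520}{67}\ \text{ for }\Q(\sqrt5);\qquad
48,\ \tfrac{480}{11},\ \tfrac{1008}{361}\ \text{ for }\Q(\sqrt2);\qquad
24,\ \tfrac{240}{23},\ \tfrac{504}{1681}\ \text{ for }\Q(\sqrt3).$$
If $\f N=(1)$, let $A_1,A_2,A_3$ be $E_2^3$, $E_2E_4$, $E_6$. Otherwise let
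$\varpi$ be a totally positive generator of $\f N$, of norm $N=5$ or 9, and put
$$E_j^\pm(\tau)=\bigl(N^{j/2}E_j(\varpi\tau)\pm E_j(\tau)\bigr)/(N^{j/2}\pm1).$$
This form has Atkin--Lehner eigenvalue $\pm1$. In this case let $A_1,A_2,A_3$ be
$(E_2^-)^3$, $E_2^-(E_2^+)^2$, $E_6^-$. In all cases the three forms have constant
term 1. As functions on $G(\A)$ they transform under $\cK$ by the same character
$\epsilon$, of order at most 2.

Apart from $\f m_0$ there is just one integral ideal $\f m_1$ in its narrow class
with $\Nm\f m_1\le\Nm\f m_0$. It is $(1+\sqrt3)$ in the last case and $(1)$ in the
others. For totally positive $m'$ and $m''$ we have
$\Nm(m'+m'')^{1/2}\ge\Nm(m')^{1/2}+\Nm(m'')^{1/2}$, with equality only if
$m'/m''$ is rational. So in computing the coefficients of a product at $\f m_1$
and $\f m_0$, the only cross term comes from $m=m/2+m/2$ when $\f m_0=(2)$. The
table lists the pairs $(a,b)$ of coefficients at $\f m_1$ and $\f m_0$, and the
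line through the first two pairs.
\begin{center}\small
\setlength{\tabcolsep}{4pt}\renewcommand{\arraystretch}{1.5}
\begin{tabular}{cccc|ccc|c}
$K$&$\f D$&$\f N$&$\f m_0$&$A_1$&$A_2$&$A_3$&line\\ \hline
$\Q(\zeta_5)$&$1-\zeta_5$&$\sqrt5$&2&$(-90,2250)$&$(10,-750)$&
$-\frac{630}{2077}(1,1025)$&$30a+b=-450$\\
$\Q(\sqrt5,\sqrt{-3})$&$\sqrt{-3}$&3&2&$(-45,450)$&$(9,-171)$&
$-\frac{45}{871}(1,1025)$&$23a+2b=-135$\\
$\Q(\zeta_8)$&$\sqrt2$&1&$\sqrt2$&$(144,432)$&$(\frac{1008}{11},\frac{5904}{11})$&
$\frac{1008}{361}(1,33)$&$2a+b=720$\\
$\Q(\zeta_{12})$&1&1&2&$(72,2232)$&$(\frac{792}{23},\frac{27144}{23})$&
$\frac{504}{1681}(1,1057)$&$b-28a=216$\\
$\Q(\zeta_{12})$&1&1&$\sqrt3$&$(216,288)$&$(\frac{3816}{23},\frac{8928}{23})$&
$\frac{504}{1681}(33,244)$&$2a+b=720$
\end{tabular}
\end{center}
The third pair is never on the line. So some linear combination $\Xi$ of the
$A_i$ has constant term 0, coefficient 0 at $\f m_1$, and coefficient 1 at
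$\f m_0$.

Let $E=P\Phi$ be the Eisenstein series of weight $\kappa-6\ge2$, for the action of
$\cK$ on $\cS$ twisted by $\epsilon$, with $\Phi_t(\tau)(\phi)=\phi(0)$. It is
holomorphic with constant term $\phi(0)$. In weight 2 it is defined by Hecke
summation, and these statements remain true because $F\ne\Q$ (see [F]). Then
$g=\Xi E$ is a cusp form of weight $\kappa$. On indices of size at most $\nu_0$ its
coefficient is 1 if $\f m(x)=\f m_0$ and $\mu=0$, and is 0 otherwise. So
$\sum\beta(x)c_g(x)>0$, contradicting Lemma 3. This proves Theorem 1(b).

\paragraph{The bound 13.}
It remains to treat $F=\Q$. If $n\ge13$, Lemma 4 gives $d_K\le(2\pi/3)^2<5$. So
from now on let $K$ be $\Q(i)$ or $\Q(\sqrt{-3})$, with any $n\ge4$. Rescale so
that $\f c=\Z$, and write $\f N=(N)$. The class number is one, so a modular form
is determined by its component at $t=1$. This component is a vector valued
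modular form for $G(\Q)\cap\cK$, which acts on the upper half plane as the group
generated by $\Gamma_0(N)$ and $\tau\mapsto-1/N\tau$. There is one cusp. Let $m_0$
be the largest $m$ among the types $(1,m,\mu)$ of zeros of $\Psi$.

By Serre duality, as in [B3, Theorem 3.1], a principal part compatible with the
stabilizer of the cusp belongs to a weakly holomorphic $\cS$-valued form of
weight $2-\kappa$ if and only if it annihilates the coefficients of all cusp
forms of weight $\kappa$. Spread each value $\beta(x)$ evenly over the pairs
$(m,\mu)$ representing $x$, and call the result $\beta'$. Lemma 3 then gives a form
$$f=\sum\beta'(m,\mu)q^{-m}\phi_\mu+O(1)$$
of weight $1-n$, with a pole of order exactly $m_0$. We use the familiar device
(see for example [F-S]) of multiplying by an eta product. The function
$$f_*=f(\tau)\,(\eta(\tau)\eta(N\tau))^{n-1}$$
is holomorphic, has invariant norm, and has order $(n-1)(N+1)/24-m_0$ at the cusp.
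By the maximum principle
\begin{equation}\label{eta}
(n-1)(N+1)\le24m_0,
\end{equation}
and $f_*$ is constant if equality holds.

By \eqref{root} the ideal $\f b=(1-\xi)\f n\f D^{-1}m_0^{-1}$ is integral. As $m_0$
is rational, this and \eqref{eta} give the following bounds.
$$\begin{array}{c|cccc}
K&\Q(i)&\Q(i)&\Q(\sqrt{-3})&\Q(\sqrt{-3})\\
N&1&2&1&3\\ \hline
m_0\le&1&1&1&2\\
n\le&13&9&13&13
\end{array}$$
This completes the proof of Theorem 1(a).

If $n=13$, equality holds in \eqref{eta} and $m_0$ attains its bound. This forces
$\f b=(1)$, and so $\mu=0$, for every zero with $m=m_0$. Hence the constant $f_*$
is a nonzero multiple of $\phi_0$. The transformation of $f$ under
$\tau\mapsto-1/N\tau$ shows that $\phi_0$ is an eigenvector of
$D(\varepsilon)^{-1}w$, where $\varepsilon$ generates $\f n$. But this operator
takes $\phi_0$ to a multiple of the characteristic function of $\hat L^\sharp$.
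So $L^\sharp=L$. If $N=1$, this says that the trace form of $L$ is even and
unimodular, hence is $II_{26,2}$. If $N=3$, it says that $L$ is a self-dual
Eisenstein lattice, hence is $\cE^{13,1}$ by [A1, Theorem 7.1]. This proves
Theorem 1(c).

Finally, the lattice $L=\cE^{n,1}$ has the properties in Lemma 1, with
$L^\sharp=L$ and $N=3$. Suppose that $a\cH_1+b\cH_2$ is the divisor of a form. Then
$n\le13$ by Theorem 1. Divide by the $b$th power of the form with divisor
$6(15-n)\cH_1+\cH_2$ constructed above. If $a\ne6(15-n)b$, the quotient or its
inverse is a reflective form with $m_0=1$, and \eqref{eta} gives $n\le7$. This
proves Theorem 2.

\paragraph{References.}\mbox{}

{\parindent=0pt\parskip=3pt

[A1] D. Allcock, New complex- and quaternion-hyperbolic reflection groups, Duke
Math. J. 103 (2000).

[A2] D. Allcock, The Leech lattice and complex hyperbolic reflections, Invent.
Math. 140 (2000).

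[A-C-T] D. Allcock, J. Carlson, D. Toledo, A complex hyperbolic structure for
moduli of cubic surfaces, alg-geom/9709016.

[A-F] D. Allcock, E. Freitag, Cubic surfaces and Borcherds products, Comment.
Math. Helv. 77 (2002).

[Ba] T. Basak, A new complex reflection group in $PU(9,1)$ and the Barnes--Wall
lattice, Pacific J. Math. 307 (2020).

[B1] R. E. Borcherds, Automorphic forms with singularities on Grassmannians,
Invent. Math. 132 (1998).

[B2] R. E. Borcherds, An automorphic form related to cubic surfaces,
math/0002079.

[B3] R. E. Borcherds, The Gross--Kohnen--Zagier theorem in higher dimensions,
Duke Math. J. 97 (1999).

[F] E. Freitag, Hilbert modular forms, Springer, 1990.

[F-S] E. Freitag, R. Salvati Manni, A three dimensional ball quotient,
arXiv:1201.0131.

[G] H. J. Godwin, On totally complex quartic fields with small discriminants,
Proc. Cambridge Philos. Soc. 53 (1957).

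[K-M] S. Kudla, J. Millson, The theta correspondence and harmonic forms I, Math.
Ann. 274 (1986).

[M-O] Y. Maeda, K. Ohara, Finiteness of free algebras of modular forms on unitary
groups, arXiv:2505.13698.

[Me] I. Metzler, A new converse theorem for Borcherds products, arXiv:2512.20701.

[Mu] G. Mui\'c, On a construction of certain classes of cuspidal automorphic
forms via Poincar\'e series, Math. Ann. 343 (2009).

[O] A. M. Odlyzko, Bounds for discriminants and related estimates for class
numbers, regulators and zeros of zeta functions: a survey of recent results,
J. Th\'eor. Nombres Bordeaux 2 (1990).

[S] N. R. Scheithauer, On the classification of automorphic products and
generalized Kac--Moody algebras, Invent. Math. 164 (2006).

[Wa] H. Wang, On the classification of reflective modular forms,
arXiv:2301.12606.

[W-W] H. Wang, B. Williams, Free algebras of modular forms on ball quotients,
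arXiv:2105.14892.

[We] A. Weil, Sur la formule de Siegel dans la th\'eorie des groupes classiques,
Acta Math. 113 (1965).

[Y] H. Yao, The injectivity of the Kudla--Millson lift on unitary Shimura
varieties, arXiv:2611.21692.

}
\end{document}
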